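\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\w}{\omega}
\newcommand{\s}{\sigma}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\nle}{\nleqslant}
\newcommand{\rest}{\!\upharpoonright\!}
\newcommand{\RR}{\mathcal R}
\newcommand{\bz}{\mathbf 0}
\newcommand{\dg}[1]{\mathbf{#1}}
\newcommand{\lt}[1]{\mathtt{#1}}
\newcommand{\ar}[1]{\xrightarrow{\,#1\,}}
\newcommand{\conc}{{}^{\frown}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{The relativised c.e.\ degrees determine their oracle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If the degrees c.e.\ in and above $\dg x$ are isomorphic to the degrees c.e.\ in and above $\dg y$, then $\dg x=\dg y$. When $\dg y$ is arithmetical, elementary equivalence is enough; in particular, no proper relativisation of the c.e.\ degrees has the same theory as the c.e.\ degrees.
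\end{abstract}

\maketitle

\section{Introduction}

One of the first things learnt in computability theory is that proofs relativise. The splitting theorem, the density theorem and the construction of a minimal pair all go through in the presence of an arbitrary oracle, and none of them seems to notice which oracle it has been given. It is natural to ask whether the structures that these theorems describe notice it.

\begin{definition}
For a Turing degree $\dg x$, let $\RR^{\dg x}$ be the partial ordering of the degrees which are c.e.\ in and above $\dg x$. We write $\RR$ for $\RR^{\bz}$.
\end{definition}

Sacks \cite{SacksBook} conjectured that the orderings $\RR^{\dg x}$ are all isomorphic. This was refuted by Shore \cite{Shore}, who used finitely generated partial lattices to show that if $\RR^{\dg x}\cong\RR^{\dg y}$ then $\dg x$ and $\dg y$ have the same arithmetic degree. With their coding of models of arithmetic, Nies, Shore and Slaman \cite{NSS} improved the conclusion to $\dg x''=\dg y''$. They also showed that if $\RR^{\dg x}$ is elementarily equivalent to $\RR$, then $\dg x''=\bz''$.

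As far as we know this is where the problem has remained, and there is a good reason for it to stop at the double jump. The ordering of $\RR^{\dg x}$ is $\Sigma^0_3(\dg x)$. Suppose that we code a set by assigning an order-theoretic fact to each of its bits. After applying an isomorphism we have no control over the indices of the reductions which witness these facts, and so we recover the set only at the $\Sigma^0_3$ level. For a low oracle this gives no information at all. The corresponding barrier for the ordering of all Turing degrees has recently been passed, in OpenAI's proof of its rigidity \cite{OpenAI}. That argument applies Baire category to a Borel representation of an automorphism, a tool which is not available for the countable structures $\RR^{\dg x}$.

In this paper we solve the isomorphism problem completely. Our main result is:

\begin{theorem}\label{thm_main}
If $\RR^{\dg y}$ is isomorphic to an initial segment of $\RR^{\dg x}$, then $\dg x\le\dg y$.
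\end{theorem}

\begin{corollary}\label{cor_iso}
$\RR^{\dg x}\cong\RR^{\dg y}$ if and only if $\dg x=\dg y$.
\end{corollary}

By Borel determinacy the theory of $\RR^{\dg x}$ is constant on a cone, so in general isomorphism cannot be replaced by elementary equivalence. It can when the oracle is arithmetical.

\begin{theorem}\label{thm_theory}
Let $\dg y$ be arithmetical. Then $\RR^{\dg x}\equiv\RR^{\dg y}$ if and only if $\dg x=\dg y$. In particular, $\RR^{\dg x}\equiv\RR$ only if $\dg x=\bz$.
\end{theorem}

The proof of Theorem \ref{thm_main} is self-contained. Theorem \ref{thm_theory} also uses the relativisation of a definability theorem of Nies \cite{Nies}, which we state in Section \ref{sec_proofs}.

The idea is to represent a number $m$ not by a degree, but by the length of a finite burst of activity in the enumeration of a fixed tuple of sets. Finitely many conditions on joins and meets force any enumeration of the tuple to contain such bursts. An oracle can colour each burst by its own $m^{\text{th}}$ bit, and the colouring is recorded by four degrees. As only finitely many reductions are involved, the colouring can still be read effectively after an isomorphism has been applied.

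We borrow several standard techniques, for which see \cite{Soare}. Meets are controlled by the method of Lachlan \cite{Lachlan} and Yates \cite{Yates}, and Section \ref{sec_absorb} uses the delayed permitting of Sacks's density theorem \cite{SacksDense}. The second half of Lemma \ref{lem_count} adapts the peeling of layers which is used in the study of critical triples (see Downey, Greenberg and Weber \cite{DGW}).

Our argument depends on the fact that a change in a c.e.\ set cannot be undone. We do not know whether the interval $[\dg x,\dg x']$ of all Turing degrees also determines $\dg x$.

\section{Signals}\label{sec_signals}

We begin with a language for discussing the timing of enumerations. Until Section \ref{sec_proofs} we work relative to a fixed oracle, which we suppress. ``Degree'' means c.e.\ degree. We write $\dg p\wedge\dg q\le\dg r$ if every common lower bound of $\dg p$ and $\dg q$ lies below $\dg r$; the meet need not exist. A computation which converges at stage $s$ has its output and all of its queries below $s$.

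\begin{definition}
A \emph{signal} is a computable set $G$ of pairs $(k,t)$, with $k\le t$, in which each $k$ is paired with only finitely many $t$. Its \emph{degree} is that of the function
\[ G^+(k)=\max\bigl(\{k\}\cup\{t: (k',t)\in G \text{ for some } k'\le k\}\bigr).\]
\end{definition}

The degree of a signal is c.e. It lies below $\dg p$ just in case $\dg p$ computes a function $f$ with $t\le f(k)$ for all $(k,t)\in G$. For example, the \emph{change signal} of a c.e.\ set $P$ consists of the pairs $k\le t$ such that $P\rest k$ changes at stage $t$. Its degree is below that of $P$.

We will often need to say that one stage is much later than another. To avoid keeping track of thresholds, we let numbers range over a nonprincipal ultrapower of $\w$, equipped with all relations on $\w$. This structure is $\aleph_1$-saturated, and satisfies induction for internal statements. Sets, functions, signals and degrees are always standard, and are identified with their extensions. We write $s\lesssim t$ if $s\le g(t)$ for some nondecreasing computable function $g$; we write $s\approx t$ if $s\lesssim t\lesssim s$; and we write $s\ll t$ if $t\not\lesssim s$. Finally,
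\[ k\ar{\dg p}t \]
means that $(k,t)$ belongs to a signal of degree at most $\dg p$. These relations are not internal, and we do not use them in induction hypotheses.

\begin{lemma}\label{lem_arrows}\
\begin{enumerate}
\item If $k\ar{\bz}t$ then $k\approx t$.
\item If $k\ar{\dg p}t$, $k\lesssim k'\le t'$ and $t'\approx t$, then $k'\ar{\dg p}t'$.
\item If $k\ar{\dg p}s\ar{\dg q}t$ then $k\ar{\dg p\vee\dg q}t$.
\item If $k\ar{\dg p}t$, $k\ar{\dg q}t$ and $\dg p\wedge\dg q\le\dg r$, then $k\ar{\dg r}t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) is immediate. For (2), given a signal $G$ and a suitable $g$, take the set of pairs $k'\le t'$ for which some $(k,t)\in G$ satisfies $k\le g(k')$, $t\le g(t')$ and $t'\le g(t)$. For (3) compose the two signals, and for (4) intersect them.
\end{proof}

We use this lemma without comment. The next one breaks an arrow into a chain of actual changes.

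\begin{lemma}\label{lem_clock}
Let $P_1,\dots,P_l$ be c.e.\ sets whose join has degree $\dg p$, and let $G$ be a signal of degree at most $\dg p$. There is a signal $H$ of degree at most $\dg p$ with the following properties, where we call $t$ a \emph{tick} of $k$ if $(k,t)\in H$.
\begin{enumerate}
\item Every $k$ has a first tick, and it is $\approx k$.
\item If $s<t$ are consecutive ticks of $k$, then we can effectively find a set $P_i$, the \emph{cause} of $t$, and a stage $h\in(s,t]$ at which $P_i\rest s$ changes. Moreover $h\approx t$.
\item If $(k,t)\in G$ then $k$ has a tick $t'\ge t$ with $t'\approx t$.
\end{enumerate}
\end{lemma}

We call $H$ a \emph{clock for $G$ over $P_1,\dots,P_l$}.

\begin{proof}
Let $\Phi$ compute $G^+$ from the sets $P_i$. The first tick of $k$ is the least stage $s\ge k$ at which $\Phi(k)$ converges. If the computation at a tick is destroyed at stage $h$, then the next tick is the least stage $t\ge h$ at which $\Phi(k)$ converges. The oracle can recognise the last tick. If $(k,t)\in G$, then the true computation has output at least $t$, so the last tick is at least $t$. The computable bounds exist because the ticks mentioned are found, from $k$, from $(k,h)$ and from $(k,t)$ respectively, by searches which always terminate.
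\end{proof}

We say that $t$ is \emph{$\dg w$-late for $n$} if $t>f(n)$ for every function $f$ computable from $\dg w$. In this case $n\ll t$, and $n\ar{\dg w}t$ fails.

\begin{lemma}\label{lem_late}
Let $Z$ be a c.e.\ set which is not computable from $\dg w$, and let $H$ be a signal. There are $k\le n$ such that $Z\rest k$ changes at a stage which is $\dg w$-late for $n$, and every $s>n$ with $(k,s)\in H$ is $\dg w$-late for $n$.
\end{lemma}

\begin{proof}
Let $f$ be computable from $\dg w$. Given $k$, with oracle $\dg w$ we can find $n\ge k$ such that $(k,s)\notin H$ for all $s\in(n,f(n)]$. For some $k$, $Z\rest k$ changes after stage $f(n)$, for otherwise $\dg w$ would compute $Z$. Now use saturation.
\end{proof}

\section{Absorption}\label{sec_absorb}

\subsection{Discussion}

Say that $\dg a$ and $\dg b$ are \emph{independent} if $\dg a\wedge\dg b\le\bz$ and every degree below $\dg a\vee\dg b$ is the join of a degree below $\dg a$ and a degree below $\dg b$. We show that for such a pair, a chain of changes whose last link is long and belongs to $\dg a$ is visible to $\dg a$ alone.

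\begin{lemma}\label{lem_absorb}
Let $\dg a$ and $\dg b$ be independent. Let $H$ be a signal of degree at most $\dg a\vee\dg b$, and let $L$ be a signal of degree at most $\dg a$. For some computable function $g$, the signal
\[ K_g=\{(n,t): (n,s)\in H,\ (s,t)\in L \text{ and } t>g(s) \text{ for some } s\}\]
has degree at most $\dg a$. Hence if $n\ar{\dg a\vee\dg b}s\ar{\dg a}t$ and $s\ll t$, then $n\ar{\dg a}t$.
\end{lemma}

Suppose that no $g$ works, and fix a c.e.\ set $A\in\dg a$. In this section all numbers are standard. We enumerate a set $Z$ computable from $\dg a\vee\dg b$. A tuple $e=(Z_0,Z_1,\Psi,\Lambda,\Xi)$ of two c.e.\ sets and three functionals is \emph{correct} if
\[ Z=\Psi(Z_0,Z_1),\qquad (Z_0,Z_1)=\Lambda(Z),\qquad Z_0=\Xi(A).\]
We have a requirement for each pair $(e,\varphi)$, where $\varphi$ is a partial computable function. Let $\varphi^*(k)$ be the least stage $t>k$ by which $\varphi(0),\dots,\varphi(k)$ have converged.

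A requirement changes $Z$ after seeing a pair in $K_{\varphi^*}$. One of $Z_0$ and $Z_1$ has to respond. If $\varphi$ grows quickly enough then it cannot be $Z_1$, because $\dg a\wedge\dg b\le\bz$. So $A$ responds every time, and therefore computes a bound on $K_{\varphi^*}$.

\subsection{Construction}

We use the tree of finite sequences of the outcomes $\lt d<\lt w$. Every node has a requirement and a number $n$. The root has the first requirement and $n=0$. The $\lt w$-child of a node has the same requirement and the next number. The $\lt d$-child has the next requirement and the number $0$.

At stage $t$ we visit a path of length at most $t$, and initialise the nodes to its right. If a node \emph{acts}, then its proper extensions are initialised and the stage ends. An initialised node loses its follower. A node with a follower is \emph{idle}, \emph{armed}, \emph{spent} or \emph{finished}. When visited, a node for $(e,\varphi)$ and $n$ follows the first instruction that applies.

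\begin{enumerate}
\item If it has no follower, it appoints a large follower $z$, becomes idle, and acts.
\item Suppose that it is idle; that $\Psi(Z_0,Z_1;z)=0$, with use $u$; that $\Lambda(Z)$ and $\Xi(A)$ give the current values of $(Z_0\rest u,Z_1\rest u)$ and $Z_0\rest u$; and that $\varphi(n)$ has converged. It records these computations and the current stage $p$, becomes armed, and takes outcome $\lt w$.
\item If it is armed or spent, and the recorded $\Xi$-computation has been destroyed, it takes outcome $\lt d$. If armed it becomes idle, and if spent it loses its follower.
\item If it is armed, and $Z_0\rest u$ or $Z_1\rest u$ has changed since stage $p$, it becomes finished and acts.
\item Suppose that it is armed, and that there are $(n,s)\in H$ and $(s,t')\in L$ with $\varphi^*(k)<t'\le t$, where $k=\max\{s,p\}$. It \emph{attacks}: it enumerates $z$ into $Z$, becomes spent, and acts.
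\item Otherwise it takes outcome $\lt w$ if it is armed, and $\lt d$ if not.
\end{enumerate}

\subsection{Verification}

An attack requires $p<t'\le L^+(H^+(n))$, so each node attacks only finitely often. Hence a node acts finitely often after its last initialisation, and the true path is infinite.

\subsubsection*{Delays}
Given a node $\s$ and a stage $t'$, use $A$ to search for a stage $t\ge t'$ at which either $\s$ is visited, or $\s$ is initialised, or some $\tau$ with $\tau\conc\lt d\subseteq\s$ takes outcome $\lt w$ with an $A$-correct recorded computation. The search succeeds whether $\s$ is on, to the right of, or to the left of the true path. In the third case, $\s$ will not be visited again before it is initialised. Now an attack prompted by $t'$ takes place at the first visit from stage $t'$ onwards, with no initialisation in between. So there is a nondecreasing $A$-computable function $\delta$ such that every attack prompted by $t'$ occurs by stage $\delta(t')$.

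A follower of a node with number $n$ can therefore enter $Z$ only by stage $\delta(L^+(H^+(n)))$. So $Z$ is computable from $\dg a\vee\dg b$. By independence, fix a correct tuple $e$ in which $Z_1$ is computable from $\dg b$.

\subsubsection*{Every requirement has a node with true outcome $\lt d$}
Otherwise the true path ends with nodes $\s_0,\s_1,\dots$ for a single requirement, all with true outcome $\lt w$. The function $\varphi$ of this requirement is total; let $g=\varphi^*$. Starting after the last initialisation of $\s_0$, with oracle $A$ we find, for each $n$ in turn, a later stage at which $\s_n$ takes outcome $\lt w$ with an $A$-correct recorded computation. Let $p_n$ be the stage at which this computation was recorded. Inductively, $\s_n$ is not initialised later. If it later attacked or became finished, it would take outcome $\lt d$ from then on. So it remains armed and never attacks. It follows that if $(n,t')\in K_g$ then $t'\le g(p_n)$. Thus the degree of $K_g$ is below $\dg a$, contrary to our assumption.

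\subsubsection*{The contradiction}
After an attack by a node working for $e$, one of $Z_0\rest u$ and $Z_1\rest u$ changes. So either $Z_1\rest u$ changes or the recorded $\Xi$-computation is destroyed. Let $Q$ be the set of pairs $(k,t)$ such that a node for $e$ attacks at stage $t$ with parameter $k$, and the former event happens first. The set $Q$ is computable. If $(k,t)\in Q$ then $t\le\delta(L^+(k))$, and $Z_1\rest k$ changes after stage $t$. So $Q$ is a signal whose degree is below both $\dg a$ and $\dg b$. Hence there is a total computable $\varphi$ with $t\le\varphi(k)$ for all $(k,t)\in Q$.

Let $\s$ be a node for $(e,\varphi)$ on the true path with true outcome $\lt d$, and consider stages after its last initialisation. Its attacks satisfy $t>\varphi(k)$, and so do not contribute to $Q$. Hence $\s$ is not permanently spent. While $\s$ is armed, and after it becomes finished, $Z$ does not change below the recorded $\Lambda$-use. Since $e$ is correct, $\s$ never becomes finished. So $\s$ has a final follower $z\notin Z$. Again since $e$ is correct, $\s$ is eventually armed with an $A$-correct computation, and takes outcome $\lt w$ ever after. This contradiction proves Lemma \ref{lem_absorb}.

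\section{Frames}\label{sec_frames}

\subsection{Discussion}

The picture to keep in mind is the following. A process starts at a stage $s_0$, and takes steps at widely separated stages $s_1<s_2<\cdots$. The steps are labelled by letters, which trace a path through a finite graph. If step $j$ has letter $c$, then at stage $s_j$ a set $V_c$ changes just above $s_{j-1}$, and a set $A_c$ changes just above $s_0$. The degrees of these sets satisfy certain conditions. We show that, conversely, any degrees satisfying the conditions exhibit such processes.

Our processes have two phases, each of which goes around a cycle a number of times. During the second phase, two further sets $S_0$ and $S_1$ take turns reaching back into the first phase, each time half a cycle further. A meet condition says that they advance at least this much, and a join condition says that they advance at most this much. Together these force the two phases to have the same length.

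\subsection{Systems}

Let $\Sigma$ be a finite directed graph without loops, with a distinguished vertex $\lt o$ which has no predecessors. We call the vertices \emph{letters}. For $\Gamma\subseteq\Sigma$, let $\Gamma^+$ consist of the letters in $\Gamma$ and their successors. Given degrees $\dg a_c$ and $\dg v_c$ for $c\in\Sigma$, we write $\dg a_\Gamma$ and $\dg v_\Gamma$ for their joins over $c\in\Gamma$, and we let $\dg w=\dg v_{\Sigma\setminus\{\lt o\}}$.

\begin{definition}
Degrees $\dg v_c\le\dg a_c$, for $c\in\Sigma$, form a \emph{system} if:
\begin{enumerate}
\item[(S1)] for all $\Gamma\subseteq\Sigma$, $\dg a_\Gamma$ and $\dg a_{\Sigma\setminus\Gamma}$ are independent; and
\item[(S2)] if $c\ne\lt o$ and $c\notin\Gamma^+$, then $(\dg a_\Gamma\vee\dg v_c)\wedge\dg a_c\le\dg w$.
\end{enumerate}
\end{definition}

Fix a system, and c.e.\ sets $V_c\in\dg v_c$. A \emph{lettered clock} is a signal satisfying Lemma \ref{lem_clock}(1), with a computable assignment of letters to its pairs, such that for each $c$:
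\begin{itemize}
\item the pairs with letter $c$ form a signal of degree at most $\dg a_c$; and
\item the pairs $(s,t)$ of consecutive ticks of some $k$, in which $t$ has letter $c$, form a signal of degree at most $\dg v_c$.
\end{itemize}
In the second case we call $(s,t]$ a \emph{link} with letter $c$.

\begin{lemma}\label{lem_lettered}
Every signal $G$ of degree at most $\dg v_\Sigma$ has a clock which can be lettered.
\end{lemma}

\begin{proof}
Let $H$ be a clock for $G$ over the sets $V_c$. For each $c$, apply Lemma \ref{lem_absorb} to $\dg a_c$ and $\dg a_{\Sigma\setminus\{c\}}$, with $L$ the change signal of $V_c$. Let $g$ be the maximum of the resulting functions. Give first ticks the letter $\lt o$. Suppose that $s<t$ are consecutive ticks, and that $t$ is caused by a change in $V_c$ at stage $h$. If $h>g(s)$, give $t$ the letter $c$. Otherwise call the link \emph{short}, and give $t$ the letter of $s$.

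The end of a short link is computably bounded in its beginning, and this gives the second condition. The end of a chain of short links is also computably bounded in its beginning, since each $k$ has finitely many ticks and we can decide whether the chain continues. With the choice of $g$, this gives the first condition.
\end{proof}

Now fix a lettered clock and numbers $k\le n$. We say \emph{late} for ``$\dg w$-late for $n$'', and assume that every tick of $k$ beyond $n$ is late. ``Tick'' means tick of $k$. A c.e.\ set $P$ \emph{crosses} a tick $\beta$ at stage $t$ if $P\rest\beta$ changes at stage $t$ and $\beta\ll t$.

\begin{lemma}\label{lem_tools}
Let $\beta$ be a late tick, with letter $d$.
\begin{enumerate}
\item If $n\le r\ll t$, $r\ar{\dg a_\Gamma}t$ and $t\approx\beta$, then $d\in\Gamma$.
\item If $\beta\ar{\dg a_\Gamma}t$ and $\beta\ll t$, then $n\ar{\dg a_\Gamma}t$.
\item Suppose that $s\le t\le t'$, $t'$ is late, and $c\ne\lt o$. If $n\ar{\dg a_\Gamma}t$, $s\ar{\dg v_c}t'$ and $n\ar{\dg a_c}t'$, then $c\in\Gamma^+$.
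\item If $c\ne\lt o$ and $V_c$ crosses $\beta$, then $c\in\{d\}^+$.
\item If $t>\beta$ is a tick and all ticks in $(\beta,t]$ have letters in $\Gamma$, then $\beta\ar{\dg v_\Gamma}t$.
\item Let $P_1,\dots,P_l$ be c.e.\ sets whose join has degree $\dg p\le\dg a_{\Sigma\setminus\{d\}}$. If $n\le r\ll\beta\ll t$ and $r\ar{\dg p}t$, then some $P_i$ crosses $\beta$ at a stage $\lesssim t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $r\ar{\dg a_d}t$. If $d\notin\Gamma$ then $r\ar{\bz}t$, by (S1).

(2) follows from Lemma \ref{lem_absorb}.

(3) We have $n\ar{\dg a_\Gamma\vee\dg v_c}t'$. If $c\notin\Gamma^+$ then $n\ar{\dg w}t'$, by (S2).

(4) Let $t'$ be the stage of the crossing. By (2), $n\ar{\dg a_c}t'$. Apply (3) with $s=t=\beta$.

(5) Given $s$, for each $k'\le s$ which has $s$ as a tick, $\dg v_\Gamma$ can follow the ticks of $k'$ for as long as their letters lie in $\Gamma$, and can tell when this chain ends.

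(6) Take a clock over $P_1,\dots,P_l$ for a signal witnessing $r\ar{\dg p}t$. In this clock $r$ has a tick below $\beta$ and a tick $\approx t$. By (1), it has no tick $\approx\beta$. The cause of its first tick after $\beta$ is as required.
\end{proof}

The first late tick $t$ has letter $\lt o$, since otherwise $n\ar{\dg w}t$. By (3), a late tick with letter $d$ can only be followed by a tick with letter in $\{d\}^+\cup\{\lt o\}$. For a late tick $t^*$, the \emph{run ending at $t^*$} is the sequence of ticks from the last $\lt o$-tick $\beta\le t^*$ up to $t^*$. A \emph{step} of the run is a maximal block of ticks with the same letter. The letters of the steps form a path in $\Sigma$, the \emph{word} of the run. By (1), if $s<t$ lie in different steps then $s\ll t$.

\subsection{Counting}

From now on $\Sigma$ is the graph with letters $\lt o,\lt a,\lt b,\lt 1,\dots,\lt 6,\lt e$ and a primed copy of each, whose paths from $\lt o$ to $\lt e'$ are the words $\theta_m\theta'_{m'}$, for $m,m'\ge1$. Here
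\[ \theta_m=\lt{o\,a\,b}\,(\lt{123456})^m\,\lt e \]
and $\theta'_m$ is its primed copy. We call these words \emph{phases}, with \emph{count} $m$. Let $\Sigma'$ be the set of primed letters, and let
\begin{align*}
\Pi_0&=\{\lt 1'\}, & E_0&=\{\lt a,\lt b,\lt 4,\lt 5,\lt 6,\lt 1,\lt e\}\cup\Sigma',\\
\Pi_1&=\{\lt 4',\lt e'\}, & E_1&=\{\lt 1,\lt 2,\lt 3,\lt 4,\lt e\}\cup\Sigma'.
\end{align*}

\begin{definition}
A \emph{counter} is a system on $\Sigma$ with $\dg a_{\lt e}\le\dg v_\Sigma$, together with degrees $\dg s_0$ and $\dg s_1$ such that for both $\eps<2$:
\begin{enumerate}
\item[(C1)] $\dg s_\eps\le\dg a_{\Pi_\eps}$ and $\dg s_\eps\le\dg s_{1-\eps}\vee\dg v_{E_\eps}$;
\item[(C2)] $(\dg s_{1-\eps}\vee\dg v_{E_\eps})\wedge\dg a_{\Pi_\eps}\le\dg s_\eps$;
\item[(C3)] $(\dg a_{\lt a}\vee\dg s_0)\wedge\dg a_{\Pi_0}\le\dg w$; and
\item[(C4)] $\dg v_{\Sigma\setminus\{\lt o,\lt a,\lt b\}}\wedge\dg a_{\lt e'}\le\dg s_1$.
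\end{enumerate}
\end{definition}

In the word $\theta_m\theta'_{m'}$, \emph{cell} $0$ is $\lt{ab}$, and cells $1,\dots,2m$ are the successive triples $\lt{123}$ and $\lt{456}$. \emph{Turns} $1,\dots,2m'$ are the successive primed triples. The \emph{type} of cell $i$ is the parity of $i$, and the type of turn $j$ is the parity of $j+1$. So a turn of type $\eps$ begins with a letter in $\Pi_\eps$.

\begin{lemma}\label{lem_count}
In a counter, if a run has word $\theta_m\theta'_{m'}$ then $m=m'$.
\end{lemma}

\begin{proof}
Fix c.e.\ sets $S_\eps\in\dg s_\eps$. Numbers (1)--(6) refer to Lemma \ref{lem_tools}. Let $t^*$ be the last tick of the run, $T_0$ its last $\lt b'$-tick, and $T_j$ the last tick of turn $j$. Suppose that $S_\eps$ crosses a tick of the run at stage $t$. By (2), $n\ar{\dg a_{\Pi_\eps}}t$. So by (1) and (3):
\begin{itemize}
\item[$(\dagger)$] $t\not\approx T_j$ for all $j$; and if $t\le t^*$ then $t$ lies in a link with letter in $\Pi_\eps^+$. In particular $t>T_0$, and if $t\in(T_{j-1},T_j]$ then turn $j$ has type $\eps$.
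\end{itemize}

Suppose first that $m'>m$. Let $\beta_i$ be the first tick of cell $i$. For $j=1,\dots,2m+1$, let $i=2m+1-j$, and let $\eps$ be the common type of cell $i$ and turn $j$. We show by induction on $j$ that $S_\eps\rest\beta_i$ changes at a stage in $(T_0,T_j]$.

Let $r$ be the tick preceding $\beta_i$, and let $t$ be the first tick of turn $j$. If $j=1$ then $r\ar{\dg v_{E_0}}t$, by (5). If $j>1$, let $t'\in(T_0,T_{j-1}]$ be given by the induction hypothesis. The set $E_\eps$ contains the letters of cell $i$, the first letter of cell $i+1$, and all primed letters. So by (5),
\[ r\ar{\dg v_{E_\eps}}\beta_{i+1}\ar{\dg s_{1-\eps}}t'\ar{\dg v_{E_\eps}}t.\]
In either case we also have $r\ar{\dg a_{\Pi_\eps}}t$, and so $r\ar{\dg s_\eps}t$ by (C2). By (6), $S_\eps$ crosses $\beta_i$ at a stage $\lesssim t$. Since $t\ll T_j$, by $(\dagger)$ this stage lies in $(T_0,T_j]$.

Taking $j=2m+1$, we see that $S_0$ crosses an $\lt a$-tick at some stage $t$. Then $n\ar{\dg a_{\lt a}\vee\dg s_0}t$ and $n\ar{\dg a_{\Pi_0}}t$. By (C3), $n\ar{\dg w}t$, which is impossible since $t$ is late. Hence $m'\le m$.

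\medskip

For the other inequality, let $\gamma_i$ be the first tick of the middle step of cell $i$, for $1\le i\le 2m$. Its letter is $\lt 2$ if $i$ is odd and $\lt 5$ if $i$ is even. Let $r$ be the last $\lt b$-tick. By (5) and (C4), $r\ar{\dg s_1}t^*$. By (6), $S_1$ crosses $\gamma_1$ at a stage $\lesssim t^*$.

Suppose that cell $i<2m$ has type $\eps$, and that $S_\eps\rest\gamma_i$ changes at a stage $t>T_0$. By (C1), $\gamma_i\ar{\dg s_{1-\eps}\vee\dg v_{E_\eps}}t$. Neither the letter of $\gamma_{i+1}$ nor its successor belongs to $E_\eps$. So by (6) and (4), $S_{1-\eps}$ crosses $\gamma_{i+1}$ at a stage $t'\lesssim t$.

If $i=1$ and $t\lesssim t^*$, then $t'\not\approx t^*$ by (1), so $t'<t^*$, and $(\dagger)$ gives $t'\le T_{2m'-1}$. If $t\le T_j$ and turn $j$ has type $\eps$, then $(\dagger)$ gives first $t'<T_j$, and then $t'\le T_{j-1}$. By induction on $i=2,\dots,2m$, we conclude that $i\le 2m'$ and that $S_\eps\rest\gamma_i$ changes at a stage in $(T_0,T_{2m'+1-i}]$, where $\eps$ is the type of cell $i$. Hence $m\le m'$.
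\end{proof}

\subsection{Colourings}

We need to compare one second phase with two different first phases. So we use two counters, which differ only in how they reach back.

\begin{definition}
A \emph{frame} consists of two counters, numbered $0$ and $1$, which have the same degrees $\dg a_c$ for all $c$ and the same degrees $\dg v_c$ for $c\ne\lt o'$, together with a degree $\dg f$ below both $\dg a_{\lt e'}$ and $\dg v^0_\Sigma$. Superscripts indicate the counter.

For standard $m\ge1$, an \emph{$m$-copy} in the frame is a system whose graph is a simple path of the same length as $\theta_m$, such that:
\begin{itemize}
\item if $c$ is the $i^{\text{th}}$ letter of $\theta_m$, then the $i^{\text{th}}$ $\dg v$-degree and $\dg a$-degree of the system lie below $\dg v_c$ and $\dg a_c$ respectively; and
\item its last $\dg a$-degree, which we call its \emph{end}, lies below the join of its $\dg v$-degrees.
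\end{itemize}
\end{definition}

\begin{definition}
A \emph{colouring} of a frame consists of degrees $\dg d_0,\dg d_1\le\dg a_{\lt e}$ and $\dg d'_0,\dg d'_1\le\dg a_{\lt e'}$ such that:
\begin{enumerate}
\item[(D1)] $\dg a_{\lt e}\le\dg d_0\vee\dg d_1\vee\dg w^0$ and $\dg f\le\dg d'_0\vee\dg d'_1\vee\dg w^0$; and
\item[(D2)] $(\dg d_i\vee\dg v^h_{\Sigma'})\wedge\dg d'_{1-i}\le\dg w^h$ for all $h,i<2$.
\end{enumerate}
The colouring \emph{excludes} $(m,i)$ if $\dg b\wedge\dg d_i\le\dg w^0$ whenever $\dg b$ is the end of an $m$-copy.
\end{definition}

Informally, (D1) says that every phase has a colour, and (D2) says that the two phases of a run have the same colour.

\begin{proposition}\label{prop_colour}
Let $X$ be a computable set. Every frame has a colouring which excludes $(m,1-X(m))$ for all $m\ge1$.
\end{proposition}

To define the colouring, fix a lettered clock $H^*$ in counter $0$ for the union of the change signals of a set in $\dg a_{\lt e}$ and a set in $\dg f$. Given a pair $(k,t)\in H^*$, list the letters of the ticks of $k$ up to $t$, and merge adjacent repetitions. Put $(k,t)$ into $G_i$ if the result ends with $\lt{ab}(\lt{123456})^q\lt e$ for some $q$ with $X(q)=i$. Define $G'_i$ in the same way using primed letters.

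Let $\dg d_i$ and $\dg d'_i$ be the degrees of these signals; they lie below $\dg a_{\lt e}$ and $\dg a_{\lt e'}$. We obtain a c.e.\ set $D_i\in\dg d_i$ by enumerating $\langle k,l\rangle$ at stage $t$ if $t$ is the $l^{\text{th}}$ number paired with $k$ in $G_i$. We obtain $D'_i\in\dg d'_i$ similarly.

The next lemma says that the count of a phase does not depend on the clock used to measure it.

\begin{lemma}\label{lem_align}
Consider a run of any lettered clock, in either counter, with first tick $\beta$ and last tick $t^*$. Suppose that its word contains $\theta_m$, and that $D_i$ crosses $\beta$ at a stage $t\lesssim t^*$. Then $X(m)=i$. The same holds for $\theta'_m$ and $D'_i$.
\end{lemma}

\begin{proof}
The two cases are proved in the same way. There is $k'<\beta$ with $(k',t)\in G_i$. So some segment of the $H^*$-ticks of $k'$, ending at $t$, spells $\lt{ab}(\lt{123456})^q\lt e$, with $X(q)=i$. Call these ticks \emph{foreign}, and the ticks of the run \emph{native}. We show that $q=m$.

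By Lemma \ref{lem_tools}(2), a foreign tick $r\gg\beta$ with letter $c$ satisfies $n\ar{\dg a_c}r$. The letter $\lt o'$ is not foreign, so the degrees attached to foreign links are the same in both counters. Hence Lemma \ref{lem_tools}(3) gives:
\begin{itemize}
\item[$(*)$] if a tick $r\gg\beta$ of either sequence has letter $d$, and lies in a link of the other sequence with letter $c$, then $c\in\{d\}^+$.
\end{itemize}

Call a tick \emph{numerical} if its letter is one of $\lt 1,\dots,\lt 6$, and let $\alpha$ be the last native $\lt a$-tick. By $(*)$, the foreign $\lt e$-tick $t$ comes after all native numerical ticks. The first foreign tick, whose letter is $\lt a$, comes before all of them: either it is at most $\alpha$, or $(*)$ applies to it. (A foreign tick $\gg\beta$ with letter other than $\lt e$ is $\ll t$ by (S1), and so is below $t^*$.) Hence every native numerical tick lies in a foreign link.

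In the same way, $\alpha$ comes before all foreign numerical ticks: either it is at most the first foreign tick, or $(*)$ applies to it. So the foreign numerical ticks are $\gg\beta$, and lie in native links.

Now choose one tick from each native step with letter $\lt 2$ or $\lt 5$. By $(*)$, these $2m$ ticks lie alternately in foreign links with letters in $\{\lt 2,\lt 3\}$ and in $\{\lt 5,\lt 6\}$. So $q\ge m$. Symmetrically, $m\ge q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_colour}]
Suppose that $\dg a_{\lt e}\nle\dg d_0\vee\dg d_1\vee\dg w^0$. Apply Lemma \ref{lem_late} to this join, to $H^*$, and to the chosen set in $\dg a_{\lt e}$. We get $k\le n$ and a change in that set at a stage $t$. By Lemma \ref{lem_clock}(3), $k$ has a tick $t^*\approx t$, which is $(\dg d_0\vee\dg d_1\vee\dg w^0)$-late for $n$. By Lemma \ref{lem_tools}(1) its letter is $\lt e$, so the word of the run ending at $t^*$ is a phase. Hence $(k,t^*)\in G_0\cup G_1$, contradicting lateness. The argument for $\dg f$ is the same, with $\lt e'$ in place of $\lt e$. This gives (D1).

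For (D2), work in counter $h$. Suppose that $Z$ is c.e.\ and computable from both $\dg d_i\vee\dg v_{\Sigma'}$ and $\dg d'_{1-i}$, but not from $\dg w$. The degree of $Z$ is below $\dg v_\Sigma$ and $\dg a_{\lt e'}$. Take a lettered clock for its change signal, and apply Lemma \ref{lem_late}. As above, we obtain a run from $\beta$ to a tick $t^*$ with letter $\lt e'$, such that $n\ar{\deg Z}t^*$. By Lemma \ref{lem_count}, its word is $\theta_m\theta'_m$ for some $m$.

By Lemma \ref{lem_tools}(6), $D'_{1-i}$ crosses $\beta$ at a stage $\lesssim t^*$. So does either $D_i$ or some $V_c$ with $c\in\Sigma'$, and the latter is ruled out by Lemma \ref{lem_tools}(4). Now Lemma \ref{lem_align} gives both $X(m)=i$ and $X(m)=1-i$.

Finally, let $\dg b$ be the end of an $m$-copy. Suppose that $Z$ is c.e.\ and computable from both $\dg b$ and $\dg d_i$, but not from $\dg w^0$. Take a lettered clock for its change signal in the copy, and apply Lemma \ref{lem_late} with $\dg w^0$. We obtain a run, from $\beta$ to $t^*$, which traverses the whole graph of the copy, with $n\ar{\dg d_i}t^*$. Renaming the letters of the copy by the letters of $\theta_m$, we have a lettered clock in counter $0$, and a run with word $\theta_m$. By Lemma \ref{lem_tools}(6), $D_i$ crosses $\beta$ at a stage $\lesssim t^*$. So $X(m)=i$.
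\end{proof}

\section{Building two frames}\label{sec_build}

\subsection{Discussion}

We now build frames whose colourings carry no noncomputable information.

\begin{proposition}\label{prop_build}
There are two frames, each with an associated c.e.\ set $U$, such that:
\begin{enumerate}
\item every set computable from both sets $U$ is computable; and
\item for every colouring of either frame, there is a set $Z$, computable from its set $U$, such that for no $m\ge1$ is $(m,Z(m))$ excluded.
\end{enumerate}
\end{proposition}

Nodes called \emph{writers} perform first phases, with all possible counts. A colouring assigns a colour to each of these phases, and we would like to let $Z(m)$ be the colour of any phase with count $m$. The danger is that this colour depends on the phase, and settles only in the limit.

So nodes called \emph{linkers} watch for two phases with the same count and different colours. When a linker finds such a pair, it performs a single second phase, which continues the earlier phase in counter $0$ and the later phase in counter $1$. Whichever colour the second phase receives, (D2) is violated in one of the counters.

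A linker can only use phases which have not been overwritten by the action of other nodes. The set $U$ is needed to recognise these phases, and we build two frames in order to remove it.

\subsection{Construction}

For each of the two frames, separately, we enumerate sets
\[ A_c\ (c\in\Sigma),\qquad V_c\ (c\ne\lt o'),\qquad V^h_{\lt o'},\ S^h_0,\ S^h_1\ (h<2),\qquad F,\]
and sets $A_{m,j}$ and $V_{m,j}$, for $m\ge1$ and $1\le j\le|\theta_m|$, which will form an $m$-copy. We let $U=\bigcup_cA_c$. We let $W^h$ be the union of $V^h_{\lt o'}$ and the sets $V_c$ for $c\ne\lt o,\lt o'$. A \emph{union} is a finite, possibly empty, union of sets from the two frames. At stage $s$ we only enumerate intervals of the form $(r,s]$, and we do so after inspecting computations.

Each level of the tree of strategies is devoted to one of the following tasks, and each task receives infinitely many levels.
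\begin{itemize}
\item A \emph{monitor} has two unions $P,P'$ and two functionals $\Phi,\Phi'$. Its outcomes are $\infty<\lt{fin}$.
\item A \emph{writer} has a frame and a number $m\ge1$. It has one outcome.
\item A \emph{linker} has a frame and a c.e.\ set $C$ of pairs. It has one outcome.
\end{itemize}
At stage $s$ we visit a path of length at most $s$, and initialise the nodes to its right. When a writer or a linker \emph{acts}, all weaker nodes are initialised and the stage ends.

\subsubsection*{Monitors}
A visited monitor takes outcome $\infty$ if $\Phi(P;x)$ and $\Phi'(P';x)$ converge and agree for all $x\le r$, where $r$ is the last stage at which it took this outcome ($r=0$ if there is none). We then say that the present stage \emph{covers} these numbers $x$.

\subsubsection*{Writers}
A visited writer or linker which has no \emph{anchor} takes the current stage as its anchor $s_0$, and acts. It loses the anchor, and abandons its work, if it is initialised. At its next $|\theta_m|$ visits $s_1,s_2,\dots$, a writer acts by taking a \emph{step}. At step $j$, if $c$ is the $j^{\text{th}}$ letter of $\theta_m$, it enumerates
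\[ (s_0,s_j]\text{ into }A_c\text{ and }A_{m,j},\qquad (s_{j-1},s_j]\text{ into }V_c\text{ and }V_{m,j}.\]
It has then completed a \emph{first phase}, with count $m$. At later visits it passes to its child.

\subsubsection*{Linkers}
A linker $\s$ with anchor $s_0$ passes to its child until it sees two completed first phases $\rho^0$ and $\rho^1$ of its frame such that:
\begin{itemize}
\item they were performed by nodes extending $\s$, and have the same count $m$; and
\item their anchors satisfy $s_0<x_0<x_1$, neither is currently in $U$, and $(x_0,x_1)\in C$.
\end{itemize}
Let $t_h$ be the last stage of $\rho^h$. Since $x_1\notin U$, we have $t_0<x_1$. At this and the following visits $s_1,s_2,\dots$, the linker acts by taking the steps of a \emph{second phase}. At step $j$, if $c$ is the $j^{\text{th}}$ letter of $\theta'_m$, it enumerates $(s_0,s_j]$ into $A_c$. In addition, for both $h<2$:
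\begin{enumerate}
\item If $j=1$ it enumerates $(t_h,s_1]$ into $V^h_{\lt o'}$. Otherwise it enumerates $(s_{j-1},s_j]$ into $V_c$.
\item If the step begins turn $l$, of type $\eps$, it enumerates $(r,s_j]$ into $S^h_\eps$, where $r$ is the stage of the last step of cell $2m-l$ of $\rho^h$.
\item If $c=\lt e'$, it enumerates $(r,s_j]$ into $S^h_1$, where $r$ is the stage of the $\lt b$-step of $\rho^h$. It also enumerates $(x_0,s_j]$ into $F$.
\end{enumerate}
After the last step it passes to its child. This completes the construction.

\subsection{Justification}

We first show that we have built two frames. Between initialisations a node acts finitely often, so the true path is infinite. Every interval enumerated by a node lies above its anchor.

\begin{lemma}\label{lem_clear}
Suppose that $\s$ acts at stage $r$, with anchor $s_0\le r$. If another node enumerates an interval containing $r$, then that node is stronger than $\s$, and it enumerates $s_0$ into the set $U$ of its frame.
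\end{lemma}

\begin{proof}
The other node has an anchor $x<r$, and is not initialised at stage $r$. So it is stronger than $\s$. It did not act between stages $s_0$ and $r$, so $x<s_0$.
\end{proof}

In particular, the final anchors of nodes on the true path belong to no union. If $r\notin Q$, then no union $P\subseteq Q$ changes below $r$ from stage $r$ onwards. Hence $P\subseteq Q$ implies $P\le_{\mathrm T}Q$, and the degree of a union is the join of the degrees of its terms.

All the required inequalities which do not involve meets now follow from inclusions. The only one that needs comment is $S_\eps\subseteq S_{1-\eps}\cup\bigcup_{c\in E_\eps}V_c$, in either counter. An interval enumerated into $S_\eps$ begins with a cell of type $\eps$, whose letters are in $E_\eps$. The later cells were put into $S_{1-\eps}$ at an earlier turn, and the remaining letters are in $E_\eps$.

\subsubsection*{Meets}
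Let $\tau$ be a monitor with $\tau\conc\infty$ on the true path. A \emph{$\tau$-stage} is a stage at which $\tau$ takes outcome $\infty$, after the last initialisation of $\tau\conc\infty$. An interval which contains a $\tau$-stage can only be enumerated by a node extending $\tau\conc\infty$, and so at a $\tau$-stage. Hence a computation present at a $\tau$-stage $s$ survives until the next one, unless it is destroyed at stage $s$ itself. Moreover:
\begin{itemize}
\item[$(\ddagger)$] if the $\tau$-stage $r$ covers $x$, and $\Phi(P;x)$ is destroyed at a $\tau$-stage $s\ge r$, then all $\tau$-stages in $[r,s]$ belong to $P$ by the end of stage $s$.
\end{itemize}
For otherwise the computation present at one of these stages would still be intact. The same holds for $\Phi'$ and $P'$.

\begin{lemma}\label{lem_meet}
Let $P$, $P'$ and $Q$ be unions. Suppose that whenever a node $\s$ with anchor $s_0$ takes a step at a stage $s$, there is a stage $r\in[s_0,s]$, at which $\s$ or an extension of $\s$ acted, such that $r\notin P\cap P'$ at the end of stage $s$, and $(r,s]\subseteq Q$. Then every function computable from both $P$ and $P'$ is computable from $Q$.
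\end{lemma}

\begin{proof}
Let $\tau$ be a monitor on the true path for the two reductions; its true outcome is $\infty$. Given $x$, find a $\tau$-stage $r'\notin Q$ which covers $x$. If the common value at $x$ changes later, then both computations are destroyed at a single $\tau$-stage $s\ge r'$. The stage $r$ given by the hypothesis is a $\tau$-stage. By $(\ddagger)$, $r<r'$. So $r'\in Q$, a contradiction.
\end{proof}

Taking $r=s$, we obtain Proposition \ref{prop_build}(1), and also $\dg a_\Gamma\wedge\dg a_{\Sigma\setminus\Gamma}\le\bz$. Each of the other meet conditions has the form $\dg p\wedge\dg a_\Gamma\le\dg q$. For steps which do not enumerate into $\bigcup_{c\in\Gamma}A_c$ we again take $r=s$. For the remaining steps, in counter $h$, we take:
\begin{itemize}
\item for (S2), the stage of the preceding step, which for the letter $\lt o'$ is $t_h$;
\item for (C2), the left endpoint of the interval being enumerated into $S^h_\eps$; and
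\item for (C3) and (C4), the stage of the $\lt b$-step of $\rho^h$.
\end{itemize}
In each case the inclusion $(r,s]\subseteq Q$ is immediate from the construction. By Lemma \ref{lem_clear}, and since $x_h\notin U$ when the linker starts, the only intervals of this frame which can contain $r$ are those of the current phase and of $\rho^h$. For (S2), among the sets $A_d$ these put $r$ only into those for the current letter and the preceding one, and they do not put $r$ into $V_c$. For (C2), the step at $r$ has letter $\lt 3$ if $\eps=0$, and $\lt 6$ or $\lt b$ if $\eps=1$. This letter is not in $E_\eps$, and $S^h_{1-\eps}$ has not reached $r$. For (C3) and (C4), the stage of the $\lt b$-step is not in $A_{\lt a}\cup S^h_0$, and the only set $V_c$ of counter $h$ which contains it is $V_{\lt b}$. So in each case $r\notin P$.

\subsubsection*{Splittings}
Let $Z\le_{\mathrm T}U$ be c.e., and let $\Gamma\subseteq\Sigma$. Let $\Phi(U;x)$ be $t+1$ if $x$ enters $Z$ at stage $t$, and $0$ if $x\notin Z$. Let $\tau$ be a monitor on the true path with $P=P'=U$ and $\Phi'=\Phi$. For $x\in Z$, find the first $\tau$-stage which covers $x$ and shows the correct value. Put $x$ into $Z_1$ if the preceding $\tau$-stage covered $x$ and a step with letter outside $\Gamma$ was taken there. Otherwise put $x$ into $Z_0$. This is a splitting of $Z$ into c.e.\ sets, so $Z\equiv_{\mathrm T}Z_0\oplus Z_1$.

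Let $r\notin\bigcup_{c\in\Gamma}A_c$ be a $\tau$-stage covering $x$. Suppose that a step at a stage $s\ge r$ destroys $\Phi(U;x)$. The anchor of the acting node is a $\tau$-stage which is not yet in $U$, so by $(\ddagger)$ it is below $r$. Hence the letter of the step is not in $\Gamma$. It follows that $x\in Z_0$ only if $x$ has entered $Z$ by stage $r$. So $\dg a_\Gamma$ computes $Z_0$. In the same way $\dg a_{\Sigma\setminus\Gamma}$ computes $Z_1$. This gives (S1).

Thus we have two frames. The same arguments for (S1) and (S2) show that for each $m$, the sets $A_{m,j}$ and $V_{m,j}$ form an $m$-copy.

\subsection{Verification}

It remains to prove Proposition \ref{prop_build}(2). Fix one of the frames, a colouring of it, and c.e.\ sets $D_i\in\dg d_i$ and $D'_i\in\dg d'_i$.

For a union $Q$, the \emph{interval signal} of $Q$ consists of the pairs $k\le t$ such that $(k,t]\subseteq Q$ at the end of stage $t$. Its degree is at most that of $Q$.

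\subsubsection*{Deep nodes}
In the ultrapower, call a node \emph{deep} if it extends every standard node on the true path. A phase is deep if its node is. If deep nodes act at stages $s<t$, then $s\ll t$; this is ensured by the monitors for total computable functions. A node which is stronger than a deep node, and acts at a nonstandard stage, is itself deep.

\begin{lemma}\label{lem_quiet}
Let $x$ be the anchor of a deep first phase, and let $s_1$ be the stage of its first step. Let $Q$ be a union. If $x\ar{\deg Q}t$ and $x\ll t$, then $s_1$ enters $Q$ at a stage $\lesssim t$.
\end{lemma}

\begin{proof}
Let $G$ witness the arrow, let $\Phi(Q)=G^+$, and let $\tau$ be a standard monitor on the true path for this reduction. Let $x^+$ be the $\tau$-stage following $x$; so $x^+\approx x$ and $x^+\le s_1$. At stage $x^+$, $\Phi(Q;x)$ converges with a value smaller than $t$. Seeing $(x,t)\in G$, we know that this computation will be destroyed, and we can search for the stage at which it is. So by a stage $\lesssim t$, an interval containing $x^+$ is enumerated into $Q$.

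The responsible node extends $\tau\conc\infty$, so its anchor is at most $x$. Hence it is the writer of the phase, or a stronger node. No stronger node acts between stages $x$ and $s_1$, so the interval contains $s_1$.
\end{proof}

\subsubsection*{Colours}
By (D1), we can fix a clock for the interval signal of $A_{\lt e}$ over $D_0,D_1,W^0$. Consider a completed first phase, with anchor $x$ and first step at stage $s_1$. Its \emph{colour} is $1$ if the first tick of $x$ which is at least $s_1$ is caused by $D_1$, and is $0$ otherwise.

Similarly, fix a clock for the interval signal of $F$ over $D'_0,D'_1,W^0$. We use it in the same way to define the colour of a completed second phase, taking $x$ and $s_1$ from its phase $\rho^0$. By Lemma \ref{lem_clock}(3) the required ticks exist, so the colour of a completed phase can be computed.

\begin{lemma}\label{lem_colours}\
\begin{enumerate}
\item Suppose that a deep first phase, with anchor $x$ and colour $i$, ends at stage $t$, and that $x$ is not then in $U$. Then $x\ar{\dg d_i}t$.
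\item If a deep second phase with colour $i$ ends at stage $t$, then $x_0\ar{\dg d'_i}t$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $Q=A_{\lt e}\cup W^0$. The clock has degree at most $\deg Q$. By Lemma \ref{lem_clear}, $s_1$ enters $Q$ at stage $t$. So by Lemma \ref{lem_quiet}, every tick of $x$ is either $\approx x$ or $\gtrsim t$. There is a tick $\approx t$, and $x\ll s_1\ll t$. Hence the tick which determines the colour is $\approx t$, and the tick preceding it is $\approx x$. Its cause $P$ therefore satisfies $x\ar{\deg P}t$.

If $s_1$ ever enters $W^0$, it does so by a later action of a deep node, at a stage $\gg t$. By Lemma \ref{lem_quiet}, $P$ is not $W^0$. So $P$ is $D_i$.

For (2) argue in the same way, with $\rho^0$ and $Q=A_{\lt e'}\cup W^0$.
\end{proof}

Let $C$ be the set of pairs of anchors of completed first phases, in our frame, which have different colours. This set is c.e.

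\begin{lemma}\label{lem_waits}
Some linker for our frame and $C$ lies on the true path and takes no step after appointing its final anchor.
\end{lemma}

\begin{proof}
There are infinitely many linkers for our frame and $C$ on the true path. If the lemma fails, then by transfer there is a deep one which completes a second phase, at a stage $t$, and is never initialised afterwards. Let $1-i$ be the colour of this phase. One of $\rho^0$ and $\rho^1$, say $\rho^h$, has colour $i$. By Lemma \ref{lem_colours}, and using an interval signal for the second arrow,
\[ x_h\ar{\dg d_i}t_h\ar{\dg v^h_{\Sigma'}}t.\]
Since $x_0\le x_h$, we also have $x_h\ar{\dg d'_{1-i}}t$. By (D2), $x_h\ar{\dg w^h}t$.

By Lemma \ref{lem_quiet}, the stage of the first step of $\rho^h$ belongs to $W^h$. But it was not in $W^h$ when the linker started, the linker only enumerates numbers beyond $t_h$ into $W^h$, and no stronger node acts later.
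\end{proof}

Let $\s$ be a linker given by Lemma \ref{lem_waits}. Consider the completed first phases of our frame which were performed by nodes extending $\s$, and whose anchors lie beyond the final anchor of $\s$ and outside $U$. For each $m$ there are such phases with count $m$, performed by writers on the true path. Since $\s$ never takes a step, they all have the same colour. Let $Z(m)$ be this colour. Then $Z\le_{\mathrm T}U$.

Fix a standard $m\ge1$, and let $\dg b$ be the end of the $m$-copy that we built. Take the final phase of a deep writer on the true path, for our frame and $m$. Let $x$ be its anchor and $t$ its last stage. By transfer its colour is $Z(m)$, so $x\ar{\dg d_{Z(m)}}t$. Also $x\ar{\dg b}t$. The stage of its first step never enters $W^0$, so by Lemma \ref{lem_quiet}, $x\ar{\dg w^0}t$ fails. Hence $\dg b\wedge\dg d_{Z(m)}\nle\dg w^0$, and $(m,Z(m))$ is not excluded. This proves Proposition \ref{prop_build}.

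\section{Proofs of Theorems \ref{thm_main} and \ref{thm_theory}}\label{sec_proofs}

We now make the oracles explicit.

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $\pi$ be an isomorphism from $\RR^{\dg y}$ onto an initial segment of $\RR^{\dg x}$, and let $X\in\dg x$. Take the two frames given by Proposition \ref{prop_build} relative to $\dg y$. Frames, copies, colourings and exclusion are defined in terms of the ordering below $\dg a_\Sigma$, so they are preserved by $\pi$ and by $\pi^{-1}$.

By Proposition \ref{prop_colour} relative to $\dg x$, the image of each frame has a colouring which excludes $(m,1-X(m))$ for all $m\ge1$. Pulling back, so does the frame itself. The set $Z$ given by Proposition \ref{prop_build}(2) must then agree with $X$ on all $m\ge1$. So for each of the two frames, $X$ is computable from $U$ relative to $\dg y$. By Proposition \ref{prop_build}(1), $\dg x\le\dg y$.
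\end{proof}

Corollary \ref{cor_iso} follows by symmetry.

\subsection*{Elementary equivalence}

A relation on $\RR^{\dg x}$ is \emph{bounded from below} if all degrees in its field lie above a single nonzero element of $\RR^{\dg x}$. Nies \cite{Nies} proved that for each $k\ge7$, the relations on $\RR$ which have $\Sigma^0_k$ index sets and are bounded from below are uniformly definable from parameters. We use this theorem in its relativised form: for each arity and each $k\ge7$, one formula defines from parameters, in every $\RR^{\dg x}$, all relations which have $\Sigma^0_k(\dg x)$ index sets and are bounded from below.

Call a relation \emph{small} if it is finite and bounded from below. We can quantify over small relations, by formulas which do not depend on $\dg x$. Indeed, the instances of the formula for $k=7$ include all small relations, and have bounded arithmetical complexity relative to $\dg x$. So for a fixed larger $k$, an instance which is bounded from below is infinite if and only if some instance of the formula for $k$ maps its field injectively into a proper subset.

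Any two small sets have nonzero lower bounds whose join is incomplete. If their lower bounds have a nonzero common lower bound this follows from density, and otherwise it is Lachlan's non-diamond theorem \cite{Lachlan}. By density, there are infinitely many degrees above this join. So two small sets have the same size if and only if each is mapped onto a third by a small bijection. Sizes of small sets, with addition and multiplication defined by disjoint unions and products, thus give a parameter-free interpretation of the standard model of arithmetic, uniformly in $\dg x$.

Using small functions on small linear orderings, we can quantify over finite sequences which are bounded from below, and refer to their $i^{\text{th}}$ terms. Call a finite sequence \emph{coded} if it is the termwise meet of two such sequences.

\begin{lemma}
The $m$-copies built in Section \ref{sec_build} are coded.
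\end{lemma}

\begin{proof}
Let $P$ be one of the sets $A_{m,j}$ or $V_{m,j}$, and let $B$ and $B'$ be the sets $A_{\lt o}$ and $A_{\lt a}$ of the other frame. These two sets are noncomputable, since by considering a deep phase we see that their interval signals contain pairs $x\ll t$.

Apply Lemma \ref{lem_meet} to $P\cup B$, $P\cup B'$ and $Q=P$. For a step in the other frame, take $r=s$. For a step in the frame of $P$, take the last stage, from the anchor onwards, at which the node acted and which is not in $P$. We see that $\deg P$ is the meet of its joins with $\deg B$ and $\deg B'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_theory}]
Redefine exclusion to refer only to coded copies. It is then first-order, uniformly in $m$. Proposition \ref{prop_colour} remains true. So does Proposition \ref{prop_build}, whose proof used only the copies that we built. Since $\dg y$ is arithmetical, the following is a first-order sentence.
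\begin{quote}
There are two frames such that, for any colouring of each, if for every $m\ge1$ some pair $(m,i)$ is excluded by both colourings, then there is a $\dg y$-computable set $Z$ such that no pair $(m,Z(m))$ is excluded by both.
\end{quote}
This sentence holds in $\RR^{\dg y}$. For under its hypothesis, the two sets given by Proposition \ref{prop_build}(2) agree on all $m\ge1$, and so they are $\dg y$-computable by Proposition \ref{prop_build}(1).

Suppose that $\RR^{\dg x}\equiv\RR^{\dg y}$, and let $X\in\dg x$. Apply Proposition \ref{prop_colour} to two frames witnessing the sentence in $\RR^{\dg x}$. The resulting set $Z$ agrees with $X$ on all $m\ge1$, so $\dg x\le\dg y$. In particular $\dg x$ is arithmetical, and by symmetry $\dg y\le\dg x$.
\end{proof}

\begin{thebibliography}{10}

\bibitem{DGW}
R.~Downey, N.~Greenberg and R.~Weber, \emph{Totally $\omega$-computably enumerable degrees and bounding critical triples}, J. Math. Log. \textbf{7} (2007), 145--171.

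\bibitem{Lachlan}
A.~H. Lachlan, \emph{Lower bounds for pairs of recursively enumerable degrees}, Proc. London Math. Soc. (3) \textbf{16} (1966), 537--569.

\bibitem{Nies}
A.~Nies, \emph{Parameter definability in the recursively enumerable degrees}, J. Math. Log. \textbf{3} (2003), 37--65.

\bibitem{NSS}
A.~Nies, R.~A. Shore and T.~A. Slaman, \emph{Interpretability and definability in the recursively enumerable degrees}, Proc. London Math. Soc. (3) \textbf{77} (1998), 241--291.

\bibitem{OpenAI}
OpenAI, \emph{Rigidity of the Turing degrees}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{SacksDense}
G.~E. Sacks, \emph{The recursively enumerable degrees are dense}, Ann. of Math. (2) \textbf{80} (1964), 300--312.

\bibitem{SacksBook}
G.~E. Sacks, \emph{Degrees of Unsolvability}, second edition, Annals of Mathematics Studies 55, Princeton University Press, 1966.

\bibitem{Shore}
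R.~A. Shore, \emph{Finitely generated codings and the degrees r.e.\ in a degree $\mathbf d$}, Proc. Amer. Math. Soc. \textbf{84} (1982), 256--263.

\bibitem{Soare}
R.~I. Soare, \emph{Recursively Enumerable Sets and Degrees}, Perspectives in Mathematical Logic, Springer, 1987.

\bibitem{Yates}
C.~E.~M. Yates, \emph{A minimal pair of recursively enumerable degrees}, J. Symbolic Logic \textbf{31} (1966), 159--168.

\end{thebibliography}

\end{document}
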